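\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\R{\mathbf{R}}
\def\N{\mathcal{N}}
\def\M{\mathcal{M}}
\def\e{\epsilon}

\begin{document}

\title[Brake orbits for unequal masses]{Periodic and Stable Brake Orbits for Unequal Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Celestial mechanics, three-body problem, brake orbits, triple collision, KAM theory}
\subjclass[2020]{70F07, 70F15, 70F16, 37J40, 37J46}

\begin{abstract}
We study solutions of the planar three-body problem which start from rest. For almost all masses such that no body carries more than $6/7$ of the total mass, we show that infinitely many non-collinear solutions of this kind are periodic, binary collisions being regularized. The proof is a parity argument on the triple collision manifold and involves no small mass parameter. For almost all masses with one sufficiently dominant body, we show that a set of triangles of positive measure, when dropped, never collide and never disintegrate.
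\end{abstract}

\maketitle

\section{Introduction and Main Results.}

This paper is about the fate of three bodies which are released from rest. The resulting solution of Newton's equations is called a \emph{brake orbit}. It has negative energy and zero angular momentum, and it is planar. As in the work of Moeckel, Montgomery and Venturelli \cite{MMV}, solutions are continued through binary collisions by Levi-Civita's regularization, and they end at triple collision.

The first part of the motion, up to the first collinear configuration, is studied in \cite{MMV}. The two conjectures made there have been proved by Link, Osburg, Scholz and Quaschner \cite{LOSQ}. We consider two questions about the rest of the motion. Can the bodies come to rest again? Must one of them almost always escape?

\medskip
{\bf Periodic Brake Orbits.} A solution which is at rest at two different times runs back and forth between two triangles, and so is periodic. Szebehely and Peters \cite{SP} found such an orbit numerically, and very many are now known from computation \cite{LL,HHDT}; see \cite{Mont} for a survey. The published existence proofs for non-collinear examples which we know of take place in the isosceles subproblem \cite{SM,MMV,Chen}. This subproblem has two degrees of freedom, and it exists only when two of the masses are equal. Our main result needs no symmetry of the masses.

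\begin{theorem}\label{thm:periodic}
For almost every choice of masses in which no body carries more than $6/7$ of the total mass, each negative energy level of the planar three-body problem contains infinitely many geometrically distinct, non-collinear, periodic brake orbits.
\end{theorem}

Almost every refers to Lebesgue measure on the triangle of masses with total mass $1$. The region in the theorem makes up $46/49$ of this triangle. The bound $6/7$ is there to guarantee that the three Euler configurations are \emph{spiraling} (Lemma~\ref{lem:spiral}).

\medskip
{\bf Stable Brake Orbits.} Numerical surveys of the free-fall problem, starting with that of Agekyan and Anosova \cite{AA}, show one body escaping from nearly every initial triangle. It is natural to guess that the exceptions have measure zero. This is false, at least for some masses.

\begin{theorem}\label{thm:stable}
Fix $\mu_1,\mu_2>0$ and let the masses be $\e\mu_1,\e\mu_2,1$. For all small $\e>0$ there is a linearly stable periodic brake orbit. For almost all small $\e>0$ there is a set of triangles of positive measure whose brake orbits have no collisions and remain bounded for all time.
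\end{theorem}

The periodic orbit of Theorem~\ref{thm:stable} is collinear, with regularized collisions. The bounded orbits are quasi-periodic modulo rotation and lie near it.

\medskip
{\bf Commentary.} The orbits of Theorem~\ref{thm:periodic} fall almost to triple collision, where they cross the fixed set of a time-reversing symmetry. Shooting between such a set and the zero velocity surface is the method of \cite{MMV,Chen}. The use of spiraling at an Euler restpoint to get infinitely many solutions goes back to Devaney and Moeckel \cite{Dev,Moe,Moe2}. Both ideas need a connecting orbit in the triple collision manifold. In the isosceles problem this manifold is a surface, and the connection can be located by estimating a scalar equation. For general masses it is four-dimensional, and we cannot follow its orbits.

The new point is that we do not have to. The symmetric states in the collision manifold form a hexagon, and the escaping body cannot be the same all the way around it. Where the escaping body changes there is a connecting orbit. If the connection ends at a Lagrange restpoint it is of no use to us. We cannot exclude such connections, even for an open set of masses. Instead we count them modulo $2$, and show that they cannot account for all of the changes.

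In Theorem~\ref{thm:stable} a resonance keeps the two small bodies from reaching the large one at the same time, as in Schubart's orbit \cite{Hen}. Invariant tori which meet the binary collision set appear in the work of F\'ejoz \cite{Fej}. The use of a parameter in place of a twist condition is due to Herman and Sevryuk.

The results have limits. We do not exclude binary collisions on the orbits of Theorem~\ref{thm:periodic}; the orbit found in \cite{MMV} has them too. We do not remove the exceptional null set of masses or the bound $6/7$. Nor do we settle whether every free homotopy class is realized at zero angular momentum, the case left open in \cite{MM2}.

\medskip
{\bf Outline and notation.} Section~\ref{sec:eq} sets up the flow near triple collision. Section~\ref{sec:hex} introduces the hexagon and shows that a suitable connecting orbit produces periodic brake orbits. Section~\ref{sec:cross} shows that such a connection exists and proves Theorem~\ref{thm:periodic}. Section~\ref{sec:stable}, which is independent of the others, proves Theorem~\ref{thm:stable}. Analytic means real analytic, and $\{i,j,k\}=\{1,2,3\}$ when these letters label the bodies.

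\section{Equations of Motion and Triple Collision}\label{sec:eq}

\subsection{Blow-up and regularization}
Fix the center of mass at the origin, the angular momentum at zero and the energy at $-h<0$. Modulo rotation, a configuration is given by its size $r=\sqrt I$, where $I$ is the moment of inertia, and by its shape $s$, a point of the shape sphere. The potential is $V(s)/r$. With McGehee's time $\tau$, defined by $dt=r^{3/2}d\tau$, and with $v=r'/r$ and $w=s'$, the equations are \cite{Mc,MMV}
\begin{equation}\label{eq:blowup}
r'=vr,\qquad v'=\tfrac12|w|^2-hr,\qquad \frac{Dw}{d\tau}=\nabla V-\tfrac12 vw ,
\end{equation}
and the energy relation is
\begin{equation}\label{eq:energy}
\tfrac12v^2+\tfrac12|w|^2-V(s)=-hr .
\end{equation}
A brake instant is one at which $v=0$ and $w=0$.

The collinear shapes form the equator. It is divided by the binary collision shapes $b_{12},b_{13},b_{23}$ into three open arcs. We write $C_k$ for the arc on which $m_k$ is in the middle; its ends are $b_{ik}$ and $b_{jk}$. The critical points of $V$ are three Euler saddles $E_k\in C_k$ and two Lagrange minima. The minima are mirror images of each other, and we write $L$ for either one.

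Near $b_{ij}$, take a complex coordinate on the sphere which is real on the equator and vanishes at $b_{ij}$, and write it as $z^2$. Multiply the vector field by $|z|^2$, and identify $z$ and its momentum with their negatives. This is Levi-Civita's regularization; see \cite{MM} for a global version. We obtain an analytic flow on a five-dimensional manifold with boundary, which depends analytically on the masses. The states over $b_{ij}$ with given $r$ and $v$ form a circle, parametrized by the direction in which the shape leaves $b_{ij}$.

\subsection{Flow on the collision manifold}
The boundary $\N=\{r=0\}$ is the \emph{collision manifold}. Its orbits are the zero energy solutions modulo rotation and scaling. We recall some facts from \cite{Moe}. Each critical point $p$ of $V$ gives two hyperbolic restpoints $p_\pm$, with $v=\pm v_0$ and $v_0=\sqrt{2V(p)}$. They are joined by the homothetic orbit of shape $p$. The function $v$ is strictly increasing on the nonconstant orbits in $\N$, and the part of $\N$ where $|v|$ is at most a given constant is compact.

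By \eqref{eq:energy}, an orbit in $\N$ satisfies $V(s)\ge v^2/2$. When $v^2/2$ exceeds the critical values of $V$, this confines the shape to one of three disjoint discs about the binary collisions. If an orbit reaches such a positive value of $v$ in the disc about $b_{ij}$, we say that it \emph{ejects} $m_k$. This is an open condition on the initial state and the masses. An orbit which starts with $v\ge0$ either ejects a body or converges to a restpoint $p_+$.

An eigenvalue $\lambda V(p)$ of the Hessian of $V$ at $p$ gives two eigenvalues $v_0\beta$ of the flow at $p_+$, where
\begin{equation}\label{eq:beta}
2\beta^2+\beta=\lambda .
\end{equation}
The remaining eigenvalue is $v_0$, in the direction of the homothetic orbit.

At a Lagrange point, for total mass $1$, the two values of $\lambda$ satisfy
\begin{equation}\label{eq:lagrange}
\lambda_1+\lambda_2=3,\qquad \lambda_1\lambda_2=\tfrac{27}{4}\sigma,\qquad \sigma=m_1m_2+m_1m_3+m_2m_3 .
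\end{equation}
Thus $L_+$ has in $\N$ two unstable exponents $0<\beta_1\le\beta_2<1$ and two stable exponents $-\frac12-\beta_i$. We have $\beta_1<\beta_2$ unless the masses are all equal. If $m_1=m_2$, the value of $\lambda$ along the circle of isosceles shapes is $9m_1/2$. It is the smaller value when $m_3>m_1$ and the larger when $m_3<m_1$.

At an Euler point the values of $\lambda$ are $1+2c$ along the equator and $1-c$ across it. Here $c>1$ is the ratio of the two nonzero eigenvalues of the matrix $A$ for which Newton's equations read $\ddot q=-Aq$. So the stable manifold $W^s(E_{k+})$ is a hypersurface in $\N$. The two branches of the unstable manifold in $\N$ are collinear and have $v>v_0$. They cannot return to the shape $E_k$, so they eject $m_i$ and $m_j$. By \eqref{eq:beta}, the exponents across the equator are non-real exactly when $c>9/8$. In this case $E_k$ is called \emph{spiraling}.

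\begin{lemma}\label{lem:spiral}
If $m_2\le 6(m_1+m_3)$, then $E_2$ is spiraling.
\end{lemma}

\begin{proof}
Normalize the Euler configuration by $r_{13}=1$. We may assume that $x=r_{12}\le y=r_{23}$. Put $d=y-x$, and let $\ell$ and $c\ell$ be the nonzero eigenvalues of $A$. The equations for the pairs $13$ and $12$ give
$$\ell=m_1+m_3+m_2(x^{-2}+y^{-2}),\qquad \ell<(m_1+m_2)x^{-3}.$$
Computing the trace of $A$ gives
$$(c-1)\ell=m_1(x^{-3}-1)+m_3(y^{-3}-1)+m_2d\,(x^{-3}-y^{-3}).$$
If $d\ge\frac12$, the right side exceeds $\frac14(m_1+m_2)x^{-3}$, so $c>5/4$. If $d<\frac12$, we use
$$(8c-9)\ell\ \ge\ (m_1+m_3)\Big(\frac{64}{(1+d)^3}-9\Big)+m_2\,\frac{384d^2-8}{(1-d^2)^3}.$$
The first bracket is positive, which settles the case $d^2\ge 1/48$. For $d^2<1/48$ the first bracket is at least $55-192d$, and the coefficient of $m_2$ is at least $352d^2-8$. The right side is then at least $(m_1+m_3)(7-192d+2112d^2)$, which is positive.
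\end{proof}

\begin{lemma}\label{lem:null}
Consider an analytic family of masses and of states in $\N\cap\{v\ge0\}$, parametrized by a connected manifold. Suppose that no orbit of the family converges to a Lagrange restpoint, and that at least one orbit ejects a body. Then almost every orbit of the family ejects a body.
\end{lemma}

\begin{proof}
The set $Y$ of parameters without ejection is closed. An orbit with parameter in $Y$ converges to an Euler restpoint. A nearby orbit either enters the local stable manifold or follows one of the unstable branches and ejects. So $Y$ is locally the zero set of an analytic function. Its interior is therefore closed, and hence empty. Thus $Y$ is a null set.
\end{proof}

\section{Symmetric States and Periodic Brake Orbits}\label{sec:hex}

\subsection{The hexagon}
Two kinds of states with $v=0$ are fixed by a time-reversing symmetry.

The first kind are the binary collisions. If $v=0$ at a collision, the third body is at rest relative to the center of mass of the colliding pair. The regularized solution then satisfies $q(-t)=q(t)$.

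The second kind are the collinear states whose shape velocity is perpendicular to the equator. Here all velocities are perpendicular to the line of the bodies, and $q(-t)$ is the mirror image of $q(t)$ in this line.

In both cases a brake instant at time $T$ gives another at time $-T$. So \emph{a brake orbit which passes through a symmetric state is periodic}.

Now consider the symmetric states in $\N$. Let $o(k,i)$ be the collision state over $b_{ik}$ with $v=0$ which moves along $C_k$. Let $T_{ik}$ be the arc of collision states over $b_{ik}$ with $v=0$ which leave into the closed upper hemisphere. It joins $o(k,i)$ to $o(i,k)$. Let $R_k$ be the arc of states over the closure of $C_k$ with $v=0$ which point perpendicularly into the upper hemisphere.

In the coordinate $z$ near $b_{ik}$, the arcs $C_k$ and $C_i$ lift to the two coordinate axes. A velocity perpendicular to one axis is parallel to the other. Hence $R_k$ is analytic up to its ends, and these ends are $o(i,k)$ and $o(j,k)$. The six arcs form a closed hexagon:
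\begin{equation}\label{eq:hexagon}
o(1,2)\overset{T_{12}}{\longrightarrow}o(2,1)\overset{R_1}{\longrightarrow}o(3,1)\overset{T_{13}}{\longrightarrow}o(1,3)\overset{R_3}{\longrightarrow}o(2,3)\overset{T_{23}}{\longrightarrow}o(3,2)\overset{R_2}{\longrightarrow}o(1,2).
\end{equation}
The orbits of the vertices are collinear, and the orbits of the other points are not. Opposite vertices have the same middle body.

\begin{lemma}\label{lem:vertices}
For almost all masses every vertex ejects a body. The vertex $o(k,i)$ never ejects $m_k$.
\end{lemma}

\begin{proof}
The shape of the orbit of $o(k,i)$ stays in the closure of $C_k$. This closure contains neither $b_{ij}$ nor a Lagrange point. This proves the second statement, and it allows us to apply Lemma~\ref{lem:null}. It remains to find one choice of masses for which $o(k,i)$ ejects.

View the orbit as a zero energy solution with $m_j$ initially at distance $1$ from the collision. The two-body energy of the colliding pair is $m_j(m_i+m_k)$. Fix $m_j,m_k$ and let $m_i\to0$. Then $m_i$ flies away from the other two bodies with a speed of order $m_i^{-1/2}$, and escapes with nonzero limiting velocity. On an orbit converging to a restpoint, all velocities tend to zero. So for small $m_i$ the vertex ejects.
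\end{proof}

Let $p(t)$ parametrize a side of the hexagon, and suppose that the orbit of an interior point $p(t_*)$ converges to $E_{k+}$. Follow the nearby points for a fixed long time, and evaluate a defining function of the local stable manifold of $E_{k+}$ in $\N$. If the resulting analytic function of $t$ changes sign at $t_*$, we say that the side \emph{crosses} $W^s(E_{k+})$.

\subsection{From a crossing to periodic brake orbits}

\begin{proposition}\label{prop:shoot}
Suppose that a side of the hexagon crosses $W^s(E_{k+})$ and that $E_k$ is spiraling. Then there are non-collinear periodic brake orbits of energy $-h$ on which the minimum of $r$ is arbitrarily small.
\end{proposition}

\begin{proof}
Extend $p(t)$ to a family $p(r,t)$ of symmetric states of size $r\ge0$. To do this, keep the shape and the direction, and use \eqref{eq:energy} to determine the speed. Near $E_k$ use shape coordinates $(\xi,\eta)$ in which the equator is $\eta=0$.

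\emph{Step 1: a box around the restpoint.} Choose coordinates $(r,u,x)\in\R\times\R\times\R^3$ near $E_{k+}$ in which the stable manifold is $r=u=0$, the unstable manifold is $x=0$, and the homothetic orbit is $u=x=0$. Then
$$u'=v_0\beta u+O\big(|u|(r+|u|+|x|)+r|x|\big),\qquad \beta>0.$$
For a suitable norm, $|x|$ decreases exponentially near the restpoint. Let $B$ be the box $0\le r\le\delta$, $|u|\le\e$, $|x|\le\e$. For small $\delta$ and $\e$, orbits can leave $B$ only through the faces $u=\pm\e$ and $r=\delta$. They cross these faces transversally.

The homothetic orbit reaches its brake point with $v'<0$. Nearby orbits therefore cross $v=0$ transversally near that point; call this crossing the \emph{apocenter}. The variational equation for $\xi$ along the homothetic orbit is
$$\xi''+\tfrac12v\xi'=(1+2c)V(E_k)\,\xi .$$
It preserves the quadrant $\xi>0$, $\xi'>0$. The solution tangent to the unstable manifold starts in this quadrant. Choose the sign of $u$ accordingly, and take $\e$ small after fixing $\delta$. Then for an orbit leaving through $r=\delta$ with $|u|\ge\e/2$ and $|x|$ sufficiently small, the value of $\xi'$ at the apocenter has the sign of $u$.

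\emph{Step 2: a continuum on which $\xi'=0$.} For small $r_0$ and $t_0$, a fixed time of the flow carries the rectangle $0\le r\le r_0$, $|t-t_*|\le t_0$ into the interior of $B$. The crossing hypothesis says that the two points $p(0,t_*\pm t_0)$ leave $B$ through opposite faces $u=\pm\e$. After decreasing $r_0$, the same holds for the whole edges $t=t_*\pm t_0$. An orbit which leaves through $r=\delta$ has spent a long time in $B$. So $|x|$ at its exit is as small as we like when $r_0$ is small.

Fix $0<r_1<r_0$ and consider the part $Q$ of the rectangle with $r\ge r_1$. Every orbit from $Q$ leaves $B$. Let $O_\pm\subset Q$ consist of the points which either leave through $u=\pm\e$, or leave through $r=\delta$ and have $\pm\xi'>0$ at the apocenter. By Step 1 these two sets are open and disjoint. Each contains one of the edges $t=t_*\pm t_0$. Hence their complement contains a compact connected set $K$ which meets both $r=r_1$ and $r=r_0$. On $K$ we have $\xi'=0$ at the apocenter, and the apocenter depends continuously on the initial point.

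\emph{Step 3: spiraling.} The collinear states $\eta=\eta'=0$ form an invariant set, and the orbits from the rectangle avoid it. So the polar angle of $(\eta,\eta')$ has a continuous determination on the image of the rectangle in $B$, and it can be continued along the orbits.

By the same invariance, $(\eta,\eta')$ satisfies a linear homogeneous equation along each orbit. In $B$ its matrix is close to a constant matrix with non-real eigenvalues. The angle therefore decreases at a rate bounded away from zero while the orbit is in $B$. Between $B$ and the apocenter it changes by a bounded amount.

Let $\Theta$ be the angle at the apocenter, a continuous function on $K$. On $r=r_0$ it is bounded independently of $r_1$. On $r=r_1$ it tends uniformly to $-\infty$ as $r_1\to0$. For small $r_1$, therefore, $\Theta$ is a multiple of $\pi$ at some point of $K$.

For this point $v=\xi'=\eta'=0$ at the apocenter. Its orbit is a non-collinear brake orbit through a symmetric state, so it is periodic. That state has size at most $r_0$, and $r_0$ is arbitrarily small.
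\end{proof}

\section{Existence of a Crossing}\label{sec:cross}

Let $\mathcal D$ be the set of masses with total mass $1$ and $\max m_i<6/7$, with the point of equal masses removed. It is connected and invariant under relabeling. On $\mathcal D$ we have $\sigma>6/49$, so \eqref{eq:lagrange} gives $\lambda_1>3/10$. Hence $\beta_1>1/5$, and
\begin{equation}\label{eq:five}
\beta_1<\beta_2<5\beta_1 .
\end{equation}

\begin{proposition}\label{prop:cross}
For almost all masses in $\mathcal D$, some side of the hexagon crosses the stable manifold of an Euler restpoint.
\end{proposition}

The difficulty comes from the points of the hexagon whose orbits converge to a Lagrange restpoint. We call them \emph{Lagrange passages}. We first determine which bodies are ejected on the two sides of a passage, and then count the passages.

\subsection{The rays of a Lagrange restpoint}
Suppose that $\beta_2/\beta_1$ is not an integer. By Poincar\'e's linearization theorem, the unstable manifold of $L_+$ in $\N$ has analytic coordinates $\psi_1,\psi_2$ with $\psi_i'=v_0\beta_i\psi_i$. We call the two nonconstant orbits in $\psi_1=0$ the \emph{strong rays}, and the two in $\psi_2=0$ the \emph{weak rays}.

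The strong rays depend analytically on the masses wherever $\beta_1<\beta_2$. The weak rays do so away from the \emph{walls} $\beta_2=n\beta_1$, $n=2,3,\dots$. The walls are level sets of $\sigma$, that is, arcs of circles centered at equal masses.

\begin{lemma}\label{lem:rays}
For almost all masses, each of the four rays ejects a body.
\end{lemma}

\begin{proof}
We work in the whole open triangle of masses with its center removed. Over a connected region where they are analytic, the rays of one kind form a two-sheeted cover. On a ray $v>v_0$, so a ray cannot converge to a Lagrange restpoint. By Lemma~\ref{lem:null}, if one ray in a component of the cover ejects, then almost all of them do. Call such a component \emph{good}.

Let $m_1=m_2$. Two of the rays then lie over the isosceles circle. The one which heads toward $b_{12}$ is confined to the arc between the two Lagrange points which contains $b_{12}$. That arc contains no other critical point, so this ray ejects. It is a strong ray if $m_3<m_1$ and a weak ray if $m_3>m_1$. The two rays of the other kind are interchanged by the symmetry which exchanges the labels $1$ and $2$.

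Take a region which is invariant under this exchange and contains masses $m_1=m_2$ of both sorts. Over it, one component of the cover is good. If there are two components, the exchange interchanges them, so both are good. This proves the lemma for the strong rays, and for the weak rays inside the first wall.

For the remaining weak rays we argue by induction outward. Let $U$ be a component of the region between the walls $n$ and $n+1$. Let $U'$ be the adjacent region on the inner side of the wall $n$, over which all weak rays are good. The region $U$ contains masses with one body heavier than two equal others, so at least one sheet over $U$ is good. Suppose that there is a second component.

Near a point of the wall, the Poincar\'e--Dulac theorem with parameters gives analytic coordinates on the unstable manifold in which
$$u_1'=v_0\beta_1u_1,\qquad u_2'=v_0(\beta_2u_2+\alpha u_1^n),$$
with $\alpha$ an analytic function of the masses. The weak rays are given by
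\begin{equation}\label{eq:wall}
(n\beta_1-\beta_2)\,u_2=\alpha u_1^n .
\end{equation}
If $\alpha$ vanishes on the wall, then $\alpha/(n\beta_1-\beta_2)$ is analytic, and our rays continue analytically to weak rays over $U'$.

Otherwise choose a point of the wall where $\alpha\neq0$. As the masses approach it, our rays accumulate on a point with $u_1=0$ and $u_2\ne0$. Near that point, \eqref{eq:wall} defines a connected analytic hypersurface in the space of masses and states. It contains our rays, and it also contains weak rays with the opposite sign of $u_1$. The latter lie over $U'$ or on the good sheet over $U$.

In both cases Lemma~\ref{lem:null} shows that the second component is good.
\end{proof}

\subsection{Lagrange passages}
Parametrize a side of the hexagon by $t\in[0,1]$, analytically in $t$ and in the masses $m$. Let $Z$ be the set of $(m,t)$ which are Lagrange passages. The Lagrange restpoints have the smallest positive value of $v$. Hence $(m,t)\in Z$ exactly when $v$ never exceeds that value along the forward orbit. So $Z$ is closed. It does not meet $t=0$ or $t=1$, since the vertices are collinear.

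Near $L_+$, choose coordinates $(x,u)\in\R^2\times\R^2$ on $\N$, depending analytically on the masses. Choose them so that the stable manifold is $u=0$, the unstable manifold is $x=0$, and the linearized flow is diagonal. Near a point of $Z$, follow the orbits for a fixed long time, so that $u$ becomes an analytic function of $(m,t)$. Locally $Z$ is the set $u=0$, because the other orbits leave the neighborhood with $v>v_0$. For fixed $m$, the passages thus form a compact analytic subset of $(0,1)$. In particular there are finitely many.

We need functions $\phi_i=u_i+\cdots$, $i=1,2$, which are polynomials of degree $4$ in $u$ without constant term, have coefficients analytic in $x$, and satisfy
\begin{equation}\label{eq:phi}
\phi_i'=v_0\beta_i\phi_i+O(|u|^5).
\end{equation}
Degree by degree in $u$, this is a linear equation for the coefficients along the stable manifold. The Taylor coefficient of $x^nu^k$ is found by dividing by
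$$k_1\beta_1+k_2\beta_2-n_1(\beta_1+\tfrac12)-n_2(\beta_2+\tfrac12)-\beta_i .$$
By \eqref{eq:beta} and \eqref{eq:lagrange}, the point $(\beta_1,\beta_2)$ moves on a circle. So no divisor vanishes identically, except the one belonging to $u_i$ itself. Only finitely many divisors can vanish at all.

Once enough Taylor coefficients have been found, the remainder is obtained by integrating along forward orbits in the stable manifold. The integral converges because the integrand vanishes to high order at $x=0$. Thus the $\phi_i$ exist and are meromorphic in the masses. Modulo $O(|u|^5)$ they are unique up to constant factors.

From now on we discard the null set of masses where a divisor vanishes or $\beta_2/\beta_1$ is rational. At a passage $t_*$, let $a_0$ and $b_0$ be the orders of vanishing of $\phi_1$ and $\phi_2$ as functions of $t$. Their minimum $e$ is the order of $u$. Define the \emph{type} of the passage to be
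$$(a,b)=\big(\min(a_0,5e),\ \min(b_0,5e)\big).$$
By uniqueness and \eqref{eq:phi}, the type does not depend on the coordinates or on the time for which we followed the orbits.

Assign to an orbit which ejects $m_k$ the $k$-th basis vector of $(\mathbf Z/2)^3$, and call this vector its \emph{outcome}.

\begin{lemma}\label{lem:jump}
Suppose that the four rays eject. Then all points of the side near a passage, other than the passage itself, eject. The outcome is constant on each side of the passage. The difference of the two outcomes depends only on the masses and the type.
\end{lemma}

\begin{proof}
Take $t_*=0$, and start the time $\tau$ when the orbits are near $L_+$. For $t\neq0$, the orbit leaves a small neighborhood at a time $\tau_t$ which tends to infinity as $t\to0$. The exit points accumulate on the unstable manifold. In the neighborhood, $|u|$ grows at a rate close to $v_0\beta_1$ or faster. By \eqref{eq:five} and \eqref{eq:phi},
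\begin{equation}\label{eq:lin}
\phi_i(\tau)=e^{v_0\beta_i\tau}\phi_i(0)+O(|u(\tau)|^5),\qquad 0\le\tau\le\tau_t .
\end{equation}
In particular the numbers $e^{v_0\beta_i\tau_t}\phi_i(0)$ are bounded. Pass to a sequence $t\to0$ along which they converge to limits $c_i$ and the exit points converge.

On the unstable manifold $\psi_i=\phi_i+O(|u|^5)$. Apply \eqref{eq:lin} at times far before the exit. It shows that the limiting exit point has $\psi_i=c_i$. Hence $(c_1,c_2)\ne(0,0)$.

Suppose that $a/\beta_1<b/\beta_2$. Then $a=a_0$ and $e^{v_0\tau_t}=O(|t|^{-a/\beta_1})$, so $c_2=0$. The limit lies on the weak ray selected by the sign of $\phi_1(0)$. If instead $a/\beta_1>b/\beta_2$, then $b=b_0$, and the limit lies on the strong ray selected by the sign of $\phi_2(0)$.

Since ejection is an open condition, the orbit for small $t\neq0$ has the outcome of this ray. In the first case, the difference of outcomes is $a$ times the difference for the two weak rays. In the second, it is $b$ times the difference for the two strong rays. Reflection in the equator preserves outcomes, so it does not matter which Lagrange restpoint is approached.
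\end{proof}

\subsection{Counting passages}

\begin{lemma}\label{lem:parity}
Fix a type. For each side of the hexagon, the number of passages of this type has the same parity for almost all masses in $\mathcal D$. This parity is the same for the three sides $R_k$, and it is the same for the three sides $T_{ik}$.
\end{lemma}

\begin{proof}
Fix any $m_0\in\mathcal D$, and a passage $t_0$ for these masses. Regard $u_1,u_2$ as germs of analytic functions at $(m_0,t_0)$. Let $f_1,f_2$ be the germs obtained by multiplying $\phi_1,\phi_2$ by their denominators, which depend only on $m$.

Let $P_1,\dots,P_l$ be the distinct irreducible common factors of $u_1$ and $u_2$. The function $u(m_0,\cdot)$ is not identically zero. So we may take each $P_\nu$ to be a real Weierstrass polynomial in $t-t_0$. Outside the zero set of finitely many nonzero discriminants and resultants, which are analytic functions of $m$, the following hold:
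\begin{itemize}
\item the passages near $t_0$ are exactly the real roots of the $P_\nu$;
\item these roots are simple and distinct;
\item at each root of $P_\nu$, the orders of $\phi_1$ and $\phi_2$ are the multiplicities of $P_\nu$ in $f_1$ and $f_2$.
\end{itemize}
Thus all real roots of $P_\nu$ have the same type. Their number is congruent to the degree of $P_\nu$ modulo $2$.

Since $Z$ is closed, every passage for $m$ near $m_0$ lies near one of the finitely many passages for $m_0$. So the parity is constant almost everywhere near $m_0$. The first statement follows because $\mathcal D$ is connected.

Relabeling the bodies preserves $\mathcal D$ and the types. Up to reflection, it permutes the sides $R_k$ transitively, and likewise the sides $T_{ik}$. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
Take masses in $\mathcal D$ outside the null sets of Lemmas~\ref{lem:vertices}, \ref{lem:rays} and \ref{lem:parity}. Suppose that no side crosses the stable manifold of an Euler restpoint.

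No side contains an interval of points which converge to an Euler restpoint. Indeed, an endpoint of a maximal such interval would not eject. By analyticity it could not converge to an Euler restpoint unless it were a vertex. It is not a vertex by Lemma~\ref{lem:vertices}, and it is not a passage by Lemma~\ref{lem:jump}.

So each side has only finitely many points which do not eject. At such a point converging to an Euler restpoint there is no crossing. The orbits on both sides of it therefore follow the same unstable branch and have the same outcome. Hence the outcome changes only at Lagrange passages.

By Lemmas~\ref{lem:jump} and \ref{lem:parity}, the total change of outcome is the same vector $\Delta_R$ on each side $R_k$. It is the same vector $\Delta_T$ on each side $T_{ik}$. Going once around \eqref{eq:hexagon} gives $3\Delta_R+3\Delta_T=0$, so $\Delta_R=\Delta_T$. Thus the outcomes of the six vertices alternate between two values, which may be equal.

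Suppose that one of the vertices ejects $m_k$. Then so does one vertex in each opposite pair. But $o(k,i)$ and $o(k,j)$ are opposite, and by Lemma~\ref{lem:vertices} neither of them ejects $m_k$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
For almost all masses in $\mathcal D$, Proposition~\ref{prop:cross} gives a crossing. By Lemma~\ref{lem:spiral}, the Euler point involved is spiraling. Proposition~\ref{prop:shoot} then gives non-collinear periodic brake orbits of energy $-h$ whose minimal sizes are positive and tend to zero. Infinitely many of them are therefore geometrically distinct.
\end{proof}

\section{Stable Brake Orbits}\label{sec:stable}

\subsection{A resonant collinear orbit}
Call the large body the sun and the small ones planets. Let $q_i$ be the position of planet $i$ relative to the sun, and let $\e p_i$ be its momentum in the center of mass frame. After division by $\e$, the Hamiltonian is
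\begin{equation}\label{eq:ham}
H=\sum_{i=1}^2\Big(\frac{|p_i|^2}{2\mu_i}-\frac{\mu_i}{|q_i|}\Big)+\e\Big(\frac12|p_1+p_2|^2-\frac{\mu_1\mu_2}{|q_1-q_2|}\Big).
\end{equation}
For $\e=0$ we have two Kepler problems. Write $a_i$ for the semi-major axes and $G_i$ for the angular momenta per unit mass.

Fix a large integer $k$, and choose the mean motions to be $1$ and $1+1/k$. Drop the planets from rest on opposite sides of the sun, and let $x(t)$ and $y(t)$ be their distances from it. The resulting orbit has period $T=2\pi k$. At time $T/2$, one planet collides with the sun while the other is at rest.

Let $\tau_j$ be the time difference between the $j$-th collision of planet $1$ and the nearest collision of planet $2$. Over one period, the $\tau_j$ are distinct odd multiples of $\pi/(k+1)$, and they include $\pm\pi/(k+1)$. In particular the collisions are never simultaneous. Near each of them we use Jacobi coordinates for the colliding pair and regularize. The flow near our orbit is then analytic in $\e$, including at $\e=0$.

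Consider the unperturbed orbits with the same semi-major axes and with small $G_1,G_2$. Let planet $1$ be advanced by a time $\tau$, and let the apocenters make an angle $\pi+g$. Define
$$\M(\tau,G_1,G_2,g)=\int_0^T\Big(\frac1{|q_1-q_2|}-\dot q_1\cdot\dot q_2\Big)\,dt .$$
This function is analytic near the origin. To see this, integrate near each collision with respect to the eccentric anomaly of the colliding planet. Up to a constant, $-\mu_1\mu_2\M$ is the integral of the perturbation in \eqref{eq:ham}.

\begin{lemma}\label{lem:hessian}
For all large $k$, we have $\M_{\tau\tau}>0$ at the origin, and the Hessian of $\M$ in $(G_1,G_2,g)$ is positive definite there.
\end{lemma}

\begin{proof}
We first show that the time averages of
\begin{equation}\label{eq:products}
\dot x\dot y\qquad\text{and}\qquad (x^{-1}-a_1^{-1})(y^{-1}-a_2^{-1})
\end{equation}
tend to zero as $k\to\infty$. Each is a product of two functions of mean zero, one of each mean anomaly. The pair of mean anomalies becomes equidistributed on the torus, so we only have to control the singularities. These are at worst of order $|t|^{-2/3}$.

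The integral of either product over a $\delta$-neighborhood of the $j$-th collision is
$$O\big(\min(|\tau_j|^{-1/3},\ \delta^{1/3}|\tau_j|^{-2/3})\big).$$
The average of this bound over $j$ tends to zero with $\delta$, uniformly in $k$. The same holds at the collisions of planet $2$. This proves the claim.

\emph{The variables $G_1,G_2,g$.} Time reversal changes the signs of the $G_i$ and fixes $g$, so there are no mixed terms between them. We have
$$\M_{gg}=\int_0^T\Big(\frac{xy}{(x+y)^3}-\dot x\dot y\Big)dt ,$$
which is positive for large $k$.

Kepler's equation shows that the components of $q_1$ along and across its axis are
$$x-\tfrac12G_1^2(3-x/a_1)+o(G_1^2),\qquad -G_1x\dot x+o(G_1).$$
Their deviations from $x$ and $0$ are uniformly $O(G_1^2)$ and $O(G_1)$. The same formulas hold for planet $2$. Near a collision, integrate $\dot q_1\cdot\dot q_2$ by parts so that the velocity of the colliding planet does not appear. We may then expand under the integral sign. Since $(x\dot x)^{\textstyle\cdot}=x^{-1}-a_1^{-1}$, the Hessian in $(G_1,G_2)$ is the integral of
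\begin{multline*}
\frac{G_1^2(3-x/a_1)+G_2^2(3-y/a_2)}{(x+y)^2}-\frac{(G_1x\dot x+G_2y\dot y)^2}{(x+y)^3}\\
+\Big(\frac{G_1^2}{a_1}+\frac{G_2^2}{a_2}\Big)\dot x\dot y+2G_1G_2(x^{-1}-a_1^{-1})(y^{-1}-a_2^{-1}).
\end{multline*}
Now $x\dot x^2=2-x/a_1$ and $y\dot y^2=2-y/a_2$. By the Cauchy--Schwarz inequality, the first line is at least $(G_1^2+G_2^2)/(x+y)^2$, and $x+y\le4$. The second line involves only the products \eqref{eq:products}, whose averages tend to zero. So the Hessian is positive definite for large $k$.

\emph{The variable $\tau$.} Write $\tilde x(t)=x(t+\tau)$. Terms which involve only one planet have integrals independent of $\tau$. So, up to a constant, $\M(\tau,0,0,0)$ is the integral of
\begin{equation}\label{eq:cusp}
\frac1{\tilde x+y}-\frac1{4\tilde x}-\frac1{4y}-\frac12(\dot{\tilde x}-\dot y)^2\ \le\ 0 .
\end{equation}
Replace both $x$ and $y$ by the parabolic solution $(9/2)^{1/3}|t|^{2/3}$. Then the integral of \eqref{eq:cusp} over $\R$ converges. By scaling it equals $-C|\tau|^{1/3}$, with $C>0$. Its second derivative is $\frac29C|\tau|^{-5/3}$.

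Use a smooth partition of unity, independent of $\tau$, to cut the period into $k$ windows, one around each collision of planet $1$. In a piece of the integral which contains a collision, we differentiate after a translation of $t$ that holds this collision fixed. The derivatives then fall only on smooth factors. A window with $|\tau_j|$ bounded below contributes $O(1)$ to $\M_{\tau\tau}$.

If $\tau_j$ is small, subdivide the window dyadically according to the distance from the two collisions. Near its collision, each of $x$ and $y$ is the parabolic solution times an analytic function of $|t|^{2/3}$ with value $1$ at zero. By scaling, the piece at distance $2^l|\tau_j|$ contributes $O((2^l|\tau_j|)^{-5/3})$. After multiplication by $|\tau_j|^{5/3}$, its contribution converges to that of the same piece in the parabolic model.

So the window contributes $(\frac29C+o(1))|\tau_j|^{-5/3}$ as $\tau_j\to0$, uniformly in $k$. Summing over the windows gives $\M_{\tau\tau}\ge C'k^{5/3}-O(k)$ with $C'>0$.
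\end{proof}

Fix such a $k$, and fix $H$ at its unperturbed value. Reduce by rotations at zero angular momentum. Let $P$ be the return map, after one circuit of our orbit, to the section $\dot I=0$ at its brake point. It is a symplectic map in four dimensions. It is reversed by changing the sign of the velocities, and the fixed set of this involution is the surface of brake states.

As coordinates we use $(\Lambda,\tau,G,g)$. Here $\Lambda$ is the deviation of the Kepler energy of planet $1$ from its resonant value, and $G=\mu_1G_1=-\mu_2G_2$.

\begin{proposition}\label{prop:elliptic}
For small $\e>0$, the map $P$ has a fixed point which is a collinear brake state and depends analytically on $\e$. Its eigenvalues are $e^{\pm i\omega_1}$ in the collinear directions and $e^{\pm i\omega_2}$ in the others, where
$$\omega_1\sim c_1\sqrt\e,\qquad \omega_2\sim c_2\e,\qquad c_1,c_2>0 .$$
\end{proposition}

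\begin{proof}
For $\e=0$, the map fixes $\Lambda,G,g$ and sends $\tau$ to $\tau-\kappa\Lambda+O(\Lambda^2)$. By Kepler's third law $\kappa>0$.

The collinear brake states form a curve parametrized by $\Lambda$. Require that the collision near time $T/2$ be a symmetric state, so that the other planet is then at rest relative to the colliding pair. At $\e=0$ this equation has a simple root at $\Lambda=0$, because $\kappa\ne0$. The implicit function theorem gives a periodic brake orbit with $\Lambda=O(\e)$.

At resonance, the first-order changes of $\Lambda,G,g$ over one period are given by the Hamiltonian vector field of $-\e\mu_1\mu_2\M$. This is classical for orbits without collisions, and it extends to the others by continuity.

Reflection in the line splits $DP$ into two blocks of determinant $1$. For such a block $A$ we have $2-\operatorname{tr}A=\det(1-A)$. For the $(\Lambda,\tau)$ block this equals $\e\kappa\mu_1\mu_2\M_{\tau\tau}+O(\e^2)$. For the $(G,g)$ block it equals $(\e\mu_1\mu_2)^2\M_{GG}\M_{gg}+O(\e^3)$. Both leading terms are positive by Lemma~\ref{lem:hessian}.
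\end{proof}

\subsection{Invariant tori}
We use the following theorem of Sevryuk \cite{Sev}; see also \cite{BHS}.

\smallskip
\emph{Let $Y$ be a closed box in $\R^n$, and let $\omega:Y\to\R^2$ be analytic, with $1,\omega_1,\omega_2$ linearly independent as functions. Let $P_\delta$ be analytic maps, defined near $\mathbf T^2\times Y$, which are reversed by $(\theta,y)\mapsto(-\theta,y)$. Suppose that they converge to $(\theta+\omega(y),y)$ on a fixed complex neighborhood as $\delta\to0$. Then there are sets $Y_\delta\subset Y$ whose complements have measure tending to zero, smooth maps $\Psi_\delta$ commuting with the involution, and smooth maps $\omega_\delta$, such that $\Psi_\delta\to\mathrm{id}$ and $\omega_\delta\to\omega$ in $C^1$, and}
$$P_\delta\Psi_\delta(\theta,y)=\Psi_\delta(\theta+\omega_\delta(y),y)\qquad\text{for }y\in Y_\delta .$$

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
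The first statement is Proposition~\ref{prop:elliptic}. For the second, restrict $\e$ to a compact interval $\mathcal E$ of small positive numbers, on which $\omega_2'>0$.

Choose complex coordinates $z_1,z_2$ at the fixed point in which $DP$ is multiplication by $e^{i\omega_1},e^{i\omega_2}$, and the involution is complex conjugation. Put
$$z_j=\delta\sqrt{J_j}\,e^{i\theta_j},\qquad y=(J_1,J_2,\e)\in Y=[1,2]^2\times\mathcal E ,$$
and regard $\e$ as a variable which $P$ leaves fixed. The functions $1,\omega_1,\omega_2$ of $\e$ are linearly independent, by their behavior at $\e=0$. So Sevryuk's theorem applies.

The points $\Psi_\delta(0,y)$ with $y\in Y_\delta$ are fixed by the involution, so they are brake states. They lie on invariant tori. Their regularized orbits stay near the periodic orbit for all time, and hence are bounded. These points fill all of $Y$ except for a set whose measure tends to zero with $\delta$.

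It remains to discard the orbits with collisions. For each of the $2k+1$ close approaches in one circuit, let $\Gamma$ be the relative angular momentum of the pair at closest approach. It is an analytic function on the section, and it vanishes exactly when the approach is a collision. By time reversal it suffices to show that
$$f_n(y)=\delta^{-1}\,\Gamma\big(\Psi_\delta(n\omega_\delta(y),y)\big)$$
vanishes only on a null subset of $Y_\delta$, for each $n\ge0$.

The function $\Gamma$ is odd under reflection, and for $\e=0$ it is a nonzero multiple of $G$. So its linear part is a nonzero function of $z_2$ alone. Therefore, as $\delta\to0$, the function $\delta^{-1}\Gamma\circ\Psi_\delta$ converges in $C^1$ to $A(y)\cos(\theta_2+\vartheta(\e))$ with $A>0$. At a zero of $f_n$ we obtain
$$\partial_\e f_n=\pm A\,(n\omega_2'+\vartheta')+(n+1)\,o(1).$$
This is nonzero for all $n\ge n_0$ and small $\delta$, with $n_0$ independent of $\delta$. For these $n$ the zero set is null.

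For each of the finitely many $n<n_0$, consider $\Gamma\circ P^n$ as a function of the brake state and $\e$. It is analytic on a connected neighborhood of the curve of fixed points, including $\e=0$. It suffices to show that it is not identically zero. For $\Lambda=0$, its derivative in $\e$ at $\e=0$ is the integral of the perturbing torque up to the time $t_c>0$ of the approach. Up to a nonzero factor this is
$$\sin g\,\Big(\int_0^{t_c}\frac{xy\,dt}{(x^2+y^2+2xy\cos g)^{3/2}}-\int_0^{t_c}\dot x\dot y\,dt\Big).$$
The first integral is strictly decreasing in $\cos g$, and the second does not depend on $g$. So this expression is not identically zero.

We have shown that the bounded, collision-free brake states fill $Y$ up to a set whose measure tends to zero with $\delta$. By Fubini's theorem, for almost every $\e\in\mathcal E$ they have positive measure in the surface of brake states. Scaling and rotating gives a set of triangles of positive measure.
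\end{proof}

\end{document}
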